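\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}
\title{Tunnel ionization rates for atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the rate at which a weak constant electric field $F$ ionizes an atom or a molecule. For any number of electrons and any discrete eigenvalue, the lifetime is at most $\exp((\frac43\alpha^3+o(1))/F)$, where $\alpha<\infty$ is a decay rate of the unperturbed eigenfunctions. For atoms this gives an exponential lower bound on the widths of Stark resonances, for which, with more than one electron, only strict positivity seems to have been known. The exponent is exact, and is the one predicted by Oppenheimer's law, for all one-electron bound states, for two-electron ground states such as those of helium and the hydrogen molecule, and for lithium-like ions of large charge. The proof rests on a many-body Carleman estimate whose phase and weight are built from their logarithmic derivatives, following Galkowski and Shapiro.
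\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $\Delta$ be the Laplacian on $\R^{3N}$, and write $x=(x_1,\dots,x_N)$, with $x_j=(y_j,z_j)\in\R^2\times\R$. Our subject is the Hamiltonian of $N$ electrons in a constant electric field,
\[
H(F):=-\Delta+V-F\sum_{j}z_j,\qquad V:=\sum_j v(x_j)+\sum_{i<j}\frac1{|x_i-x_j|},\qquad F\ge0,
\]
acting on $\mathcal H_N:=\bigwedge^N L^2(\R^3;\mathbb C^2)$. The external potential $v$ is real. We assume that, for finitely many points $X_k\in\R^3$,
\begin{equation}\label{e:v1}
|v(x)|\le C\Big(1+\sum_k|x-X_k|^{-1}\Big),
\end{equation}
and that outside some ball $v$ is $C^1$, with
\begin{equation}\label{e:v2}
|v(x)|+|x||\nabla v(x)|\le C|x|^{-\mu},\qquad 0<\mu\le1.
\end{equation}
This covers molecules with fixed nuclei, $v=-\sum Z_k|x-X_k|^{-1}$, and in particular \emph{atoms}, $v=-Z/|x|$. By the Faris--Lavine theorem \cite[Theorem X.38]{rs}, $H(F)$ is essentially self-adjoint on smooth functions of compact support.

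Let $\Sigma_k$ be the bottom of the spectrum for $N-k$ electrons and $F=0$, with $\Sigma_N:=0$. By the HVZ theorem, $\Sigma_0\le\Sigma_1\le\dots\le\Sigma_N$, and the essential spectrum of $H(0)$ starts at $\Sigma_1$. Fix an eigenvalue $E_0<\Sigma_1$ of $H(0)$, with eigenspace $\cE$ and eigenprojection $\Pi$. The elements of $\cE$ decay exponentially \cite{ag82}. With $|z_+|^2:=\sum_j\max(z_j,0)^2$, define
\begin{gather}
\kappa:=\min_{1\le k\le N}\Big(\frac{\Sigma_k-E_0}{k}\Big)^{1/2},\label{e:kappa}\\
\alpha(\psi):=\sup\{a\mid e^{a|z_+|}\psi\in L^2\},\qquad \alpha:=\sup_{0\ne\psi\in\cE}\alpha(\psi).\label{e:alpha}
\end{gather}
When the successive ionization energies increase, $\kappa^2$ is the first of them, $\Sigma_1-E_0$.

A state $\psi\in\cE$ is no longer stationary when $F>0$. Our first result says how long it survives.

\begin{theorem}\label{t:life}
Let $N\ge1$, and let $v$ satisfy \eqref{e:v1} and \eqref{e:v2}. Then $\alpha<\infty$. For every unit vector $\psi\in\cE$, as $F\to0^+$,
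\begin{align}
\sup_{T\ge e^{S/F}}\frac1T\int_0^T\|\Pi e^{-itH(F)}\psi\|^2dt&\longrightarrow0 &&\text{if } S>\tfrac43\alpha^3,\label{e:decay}\\
\inf_{0\le t\le e^{S/F}}\|\Pi e^{-itH(F)}\psi\|^2&\longrightarrow1 &&\text{if } S<\tfrac43\kappa^3.\label{e:survive}
\end{align}
In particular, the half-life $T_F:=\inf\{t>0\mid\|\Pi e^{-itH(F)}\psi\|^2\le1/2\}$ obeys
\begin{equation}\label{e:half}
\tfrac43\kappa^3\le\liminf_{F\to0^+}F\log T_F\le\limsup_{F\to0^+}F\log T_F\le\tfrac43\alpha^3.
\end{equation}
\end{theorem}

The two sides of \eqref{e:half} agree in the following cases.

\begin{theorem}\label{t:sharp}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $N=1$, and $E_0$ is any negative eigenvalue;
\item[(b)] $N=2$, and $E_0<\Sigma_1$ is the ground state energy;
\item[(c)] $N=3$, $v=-Z/|x|$ with $Z$ sufficiently large, and $E_0$ is the ground state energy.
\end{enumerate}
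Then $\alpha=\kappa=(\Sigma_1-E_0)^{1/2}$. Hence, for every unit vector $\psi\in\cE$,
\begin{equation}\label{e:opp}
\lim_{F\to0^+}F\log T_F=\tfrac43(\Sigma_1-E_0)^{3/2}.
\end{equation}
\end{theorem}

For an atom, the field turns $E_0$ into $\dim\cE$ resonances $\zeta(F)$, whose definition is recalled in Section \ref{s:res}. Their widths are $\Gamma(F):=2|\imag\zeta(F)|$.

\begin{theorem}\label{t:res}
Let $N\ge1$ and $v=-Z/|x|$. Then $\alpha^2\le6|E_0|$, and every resonance issuing from $E_0$ satisfies
\begin{equation}\label{e:width}
\Gamma(F)\ge\exp\Big(-\frac{\frac43\alpha^3+o(1)}{F}\Big),\qquad F\to0^+.
\end{equation}
If $\dim\cE=1$, then also $\Gamma(F)\le\exp(-(\frac43\kappa^3-o(1))/F)$. In particular, for the ground state of helium, $F\log\Gamma(F)\to-\frac43(\Sigma_1-E_0)^{3/2}$.
\end{theorem}

\noindent\textbf{Remark:} For a general many-electron state we obtain the order $\log T_F\asymp1/F$, but not the limit of $F\log T_F$. We do not expect $\alpha=\kappa$ always, since a selection rule may close the lowest ionization channel. For atoms, Lemma \ref{l:atom} relates $\alpha$ to the energy levels of the ion. We do not address prefactors.
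\smallskip

The law \eqref{e:opp} goes back to Oppenheimer's study of hydrogen \cite{op28}. Its extension to complex atoms is in routine use in strong field physics \cite{adk86}. Harrell and Simon \cite{hasi80} proved the formula for hydrogen, with its prefactor, by separating variables in parabolic coordinates. For other one-electron potentials, see Wang \cite{wa90b}.

For $N\ge2$, Stark resonances were constructed by Herbst and Simon \cite{hesi81}, and Hunziker \cite{hu90} related them to decay in time. Sigal \cite{si88} and Wang \cite{wa90a} proved exponentially small \emph{upper} bounds on their widths. In the other direction, Sigal \cite{si89} showed that atoms in a field have no bound states, so that $\Gamma(F)>0$. Herbst, M\o ller and Skibsted \cite{hms95} proved absolute continuity of the spectrum for a class which includes molecules. These last two results are qualitative.

The main new assertions here are therefore \eqref{e:decay} and \eqref{e:width}. To our knowledge, no quantitative lower bound on the ionization rate was available for atoms with two or more electrons, and \eqref{e:opp} was unproved even for helium. Our bound uses no positivity of $\psi$, so it applies to fermions and to excited states. Theorems \ref{t:life} and \ref{t:sharp} also use no analyticity of $v$ at infinity. The estimate \eqref{e:survive} is a dynamical counterpart of the bounds of Sigal and Wang, and we include it to show that the exponent is exact.

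Exponential lower bounds on resonance widths are known for semiclassical operators, through the work of Burq \cite{bu02}. The underlying resolvent bounds were extended to rough potentials by Datchev \cite{da14}, Galkowski and Shapiro \cite{gash20}, and others. After rescaling, $H(F)$ is semiclassical with $h=F$, but those results do not apply to it. The field is unbounded, and $V(x/h)$ is singular and varies on the scale $h$ along collision planes which reach infinity.

Our method is that of \cite{gash20}. There, a weighted energy inequality is reduced to a pointwise condition on the logarithmic derivatives of a weight $w$ and of the slope $\varphi'$ of a phase, and these derivatives are prescribed region by region. Here the pointwise condition is the positivity of \eqref{e:A}. It lets $\varphi'$ fall to zero at almost exactly the WKB rate, which produces the constant $4/3$. It then lets $w$ decay just fast enough to offset the acceleration of the escaping electrons.

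To reach \eqref{e:A}, we replace the radial variable of \cite{gash20} by a convex function which ignores the electrons left near the nuclei. Flattening a convex function near collision planes is an idea of Graf \cite{gr90} and Yafaev \cite{ya93}, and the use of the sign of the repulsion is due to Lavine \cite{la71}. The resulting Carleman estimate, Proposition \ref{p:carleman}, is used for both halves of Theorem \ref{t:life}.

\section{Preliminary calculations and lemmata}
Put $P:=H(F)-E$, where $0\le F\le1$ and $|E-E_0|\le1$, and put $\|u\|_P:=\|u\|+\|Pu\|$. Our weighted estimates are proved for scalar functions without symmetry and then applied to each spin component. We fix $\nu:=\mu/2$ and a function $\omega\in C^\infty(\R;[0,1])$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

The Coulomb Hamiltonian in two dimensions is bounded below. So \eqref{e:v1} gives $-\Delta_y+V\ge-C$, uniformly in $z$. Integrating by parts, we find $C_0>0$ such that, for smooth $b=b(z)\ge0$ and $u\in C_c^2(\R^{3N})$,
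\begin{equation}\label{e:kin}
\int b|\nabla_zu|^2\le\int\Big(b\,\big(F\textstyle\sum_jz_j+C_0\big)+\tfrac12\Delta b\Big)|u|^2+\real\langle Pu,bu\rangle.
\end{equation}

The first lemma provides our substitute for the radial variable.

\begin{lemma}\label{l:m}
For each $\theta\in(1/2,1)$ there are $\ep>0$ and a convex function $m=m(z)$ on $\R^N$, smooth on $\{m>0\}$, with $\theta|z_+|\le m\le|z_+|$, such that the following hold on $\{m>0\}$. With $g:=|\nabla m|^2$ and $\sigma:=\sum_j\partial_jm$,
\begin{gather}
|\nabla^km|\le C_km^{1-k},\qquad \tfrac12\le g\le2,\qquad \sigma\ge\sqrt\theta\,\max\Big\{1,\ g^2,\ \frac gm\sum_jz_j\Big\},\label{e:m1}\\
\partial_jm=0\ \text{ if }z_j\le\ep m,\qquad(\partial_im-\partial_jm)(z_i-z_j)\ge0.\label{e:m2}
\end{gather}
\end{lemma}
\begin{proof}
Take $0\le\varrho\in C_c^\infty((1,2))$ of integral one, and let $\Theta(t):=\int(t-\ep r)_+^2\varrho(r)dr$. Then $\Theta$ is smooth and convex, and
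\[
(t-2\ep)_+^2\le\Theta(t)\le(t-\ep)_+^2,\qquad2(t-2\ep)_+\le\Theta'(t)\le2(t-\ep)_+.
\]
Let $m$ be the Minkowski functional of the convex set $\{\sum\Theta(z_j)\le1\}$. It vanishes when $|z_+|=0$. Otherwise, $t:=z/m$ satisfies $\sum\Theta(t_j)=1$, and hence $1\le|t_+|\le1+2\ep\sqrt N$. By the implicit function theorem,
\[
\partial_jm=\Theta'(t_j)/D,\qquad D:=\sum_it_i\Theta'(t_i)=2+O(\ep).
\]
This gives \eqref{e:m2}. It also gives $g=1+O(\ep)$ and $\sigma=\sum(t_j)_++O(\ep)$. Since $\sum(t_j)_+\ge\max\{1,\sum t_j\}$, the bounds on $m$, $g$ and $\sigma$ hold for small $\ep$.

By induction, the entries of $m^{k-1}\nabla^km$ are polynomials in $1/D$ and the quantities $t_i^p\Theta^{(l)}(t_i)$, $l\ge1$. These are bounded, because $\Theta^{(l)}(t_i)\ne0$ forces $\ep\le t_i\le2$.
\end{proof}

We note two consequences. First, \eqref{e:kin} with $b=1-\omega(m/r)$ gives
\begin{equation}\label{e:local}
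\|\one_{m\le r}\nabla_zu\|\le C(1+Fr)^{1/2}\|u\|_P,\qquad r\ge1.
\end{equation}
Second, by \eqref{e:m2},
\[
-\nabla m\cdot\nabla\frac1{|x_i-x_j|}=\frac{(\partial_im-\partial_jm)(z_i-z_j)}{|x_i-x_j|^3}\ge0,
\]
while $\nabla m\cdot\nabla$ differentiates $v(x_j)$ only where $|x_j|\ge\ep m$. So, for $s_0\ge1$ large enough, \eqref{e:v2} yields
\begin{equation}\label{e:force}
-\nabla m\cdot\nabla V\ge-Cm^{-1-\mu},\qquad m\ge s_0.
\end{equation}
We always take $s_0$ this large, and also such that $s_0^{-\nu}\le1/2$.

For a real function $a$, let $B_a:=2\nabla a\cdot\nabla+\Delta a$. With $U:=V-F\sum z_j-E$, the conjugated operator is
\[
P_\varphi:=e^\varphi Pe^{-\varphi}=-\Delta+U-|\nabla\varphi|^2+B_\varphi,
\]
and integration by parts gives
\begin{equation}\label{e:id}
\begin{split}
\real\langle P_\varphi f,B_af\rangle={}&\real\langle B_\varphi f,B_af\rangle+2\int\nabla^2a(\nabla f,\nabla\bar f)\\
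&+\int\Big(\nabla a\cdot\nabla\big(|\nabla\varphi|^2-U\big)-\tfrac12\Delta^2a\Big)|f|^2.
\end{split}
\end{equation}

Now let $\varphi\in C^2$ and $w\in C^\infty$ be functions of $s\in[s_0,\infty)$, which we evaluate at $s=m$. Primes denote derivatives in $s$. We call the pair \emph{admissible} if $w>0$, $w'\le0$, $|w^{(k)}|\le Cs^{-k}w$ for $k\le3$, and there is $s_1\in(s_0,\infty]$ such that
\[
\varphi'>0\ \text{ and }\ w=1\quad\text{on }[s_0,s_1),\qquad\varphi'=0\quad\text{on }[s_1,\infty).
\]
As in \cite{gash20}, we describe such a pair by its logarithmic derivatives,
\[
\Phi:=(\log\varphi')',\qquad\cW:=(\log w)',
\]
with $\Phi:=0$ on $[s_1,\infty)$. (Our $\cW$ is the reciprocal of the one in \cite{gash20}.)

\begin{lemma}\label{l:energy}
Let $(\varphi,w)$ be admissible, and put $G:=wB_m-w'g$. For $f\in C^2_c(\R^{3N})$ supported in $\{m\ge s_0\}$,
\begin{equation}\label{e:energy}
\real\langle P_\varphi f,Gf\rangle\ge\int wA|f|^2,
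\end{equation}
where
\begin{equation}\label{e:A}
A:=F\sigma+g^2\Big(2(\varphi')^2\Phi-\tfrac14\varphi'\Phi^2\Big)+2g\cW\Big(F\sum_jz_j+C_0\Big)-C_1m^{-1-\mu}.
\end{equation}
The constant $C_1$ depends only on $v$, $m$, and the constant in the bounds on $w^{(k)}$.
\end{lemma}
\begin{proof}
Use \eqref{e:id} with $a=a(m)$, $a'=w$. Then $B_a=wB_m+w'g$ and $B_\varphi=\varphi'B_m+\varphi''g$. Where $m\ge s_1$, we have $B_\varphi f=0$. Where $m<s_1$, we have $B_a=B_m$ and
\[
\real\big(B_\varphi f\,\overline{B_mf}\big)\ge\varphi'|B_mf|^2-|\varphi''|g|f||B_mf|\ge-\tfrac14g^2\varphi'\Phi^2|f|^2.
\]
Put $b:=-2w'g\ge0$. Since $m$ is convex,
\begin{gather*}
\nabla m\cdot\nabla|\nabla\varphi|^2=2g^2(\varphi')^2\Phi+2(\varphi')^2\nabla^2m(\nabla m,\nabla m)\ge2g^2(\varphi')^2\Phi,\\
2\nabla^2a(\nabla f,\nabla\bar f)\ge2w'|\nabla m\cdot\nabla f|^2\ge-b|\nabla_zf|^2.
\end{gather*}
We estimate $\int b|\nabla_zf|^2$ by \eqref{e:kin}. As $P_\varphi=P$ on the support of $b$, the term $\real\langle Pf,bf\rangle$ can be moved to the left, where it turns $B_a$ into $B_a+b=G$. Finally, $-\nabla a\cdot\nabla U=w(F\sigma-\nabla m\cdot\nabla V)$ is bounded below using \eqref{e:force}, and $|\Delta^2a|+|\Delta b|\le Cwm^{-3}$.
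\end{proof}

We will also use two standard facts about eigenfunctions; see \cite{ag82}. If $\phi$ is an eigenfunction, with eigenvalue $\lambda$, of a semibounded Schr\"odinger operator $H$, and $\Psi$ is bounded and Lipschitz, then, in the sense of forms,
\begin{equation}\label{e:agmon}
\langle(H-\lambda-|\nabla\Psi|^2)e^\Psi\phi,e^\Psi\phi\rangle=0.
\end{equation}
By truncation, if $H=H(0)$, $\Psi$ is Lipschitz and $e^\Psi\phi\in L^2$, then $e^\Psi\phi\in H^1$. The second fact is the following.

\begin{lemma}\label{l:ims}
For each $\eta>0$ there is $R>0$ such that, with $n(x):=\#\{j\mid|x_j|>2R\}$, we have $H(0)\ge\Sigma_{n(x)}-\eta$ as forms on $\mathcal H_N$.
\end{lemma}
\begin{proof}
Take $\chi_0^2+\chi_1^2=1$ on $\R^3$, with $\chi_0$ supported in $\{|x|\le2R\}$, $\chi_1$ supported in $\{|x|\ge R\}$, and gradients $O(1/R)$. For $J\subset\{1,\dots,N\}$, let $\chi_J:=\prod_{j\in J}\chi_1(x_j)\prod_{j\notin J}\chi_0(x_j)$. If $u\in\mathcal H_N$, then $\chi_Ju$ is antisymmetric in the electrons outside $J$. Discarding the kinetic energy and the repulsion of those in $J$,
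\[
\langle H(0)\chi_Ju,\chi_Ju\rangle\ge(\Sigma_{|J|}-CR^{-\mu})\|\chi_Ju\|^2.
\]
On the support of $\chi_J$ we have $n(x)\le|J|$. Now sum over $J$; the localization error is $O(R^{-2})$.
\end{proof}

\section{Proof of the main estimate}
For $\beta>0$ and $F>0$, let
\begin{equation}\label{e:rho}
\rho_F(s):=\int_0^s(\beta^2-Ft)_+^{1/2}dt,\qquad\text{so that}\qquad2\rho_F(s)=\frac{4\beta^3}{3F}\quad\text{for }s\ge\frac{\beta^2}F.
\end{equation}
In this section we find an admissible pair for which $A>0$ and $\varphi$ is only slightly larger than $\rho_F$. From here on, the constants $c,C>0$ may change from line to line, but do not depend on $F$.

\begin{proposition}\label{p:key}
Fix $\beta>0$, $S>\frac43\beta^3$ and $M>0$. There are $\theta\in(1/2,1)$, $S_1\in(0,\theta S)$, $s_0$ and $F_0>0$ such that, with $m$ as in Lemma \ref{l:m}, for each $F\in(0,F_0]$ there is an admissible pair satisfying
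\begin{gather}
A\ge cm^{-1-\nu},\qquad m\ge s_0,\label{e:key}\\
0\le\varphi'\le C,\qquad\varphi(s_0)=0,\qquad2\varphi\le S_1/F,\qquad w(s)\le C(1+Fs)^{-\theta/2},\label{e:upper}\\
w(m)=1\quad\text{and}\quad\varphi(m)\ge\rho_F(|z_+|)+cm-C,\qquad s_0\le m\le M/F.\label{e:lower}
\end{gather}
\end{proposition}

Fix $\gamma>\beta$ with $\frac43\gamma^3<S$. For $\theta\in(1/2,1)$, put
\[
t_1:=\gamma^2,\qquad t_0:=\gamma^2/\theta,\qquad t_2:=t_1+4(t_0-t_1),
\]
and define $q$ by $q(0)=\gamma$, $q=0$ on $[t_2,\infty)$, and
\[
(\log q)'(t)=\begin{cases}-\dfrac1{2(t_0-t)},&0\le t\le t_1,\\[2ex]-\dfrac2{t_2-t},&t_1\le t<t_2.\end{cases}
\]
Thus $q=(\gamma^2-\theta t)^{1/2}$ on $[0,t_1]$, and $q$ is a multiple of $(t_2-t)^2$ on $[t_1,t_2]$. It follows that $q\in C^1$ and
\begin{equation}\label{e:q}
(q^2)'\ge-\theta,\qquad(q')^2\le Cq,\qquad q(t)\ge(\gamma^2-t)_+^{1/2}.
\end{equation}
Moreover $S_1:=2\int_0^\infty q$ tends to $\frac43\gamma^3$ as $\theta\to1$. We fix $\theta$ so that $S_1<\theta S$ and $\beta<\theta\gamma$, and set $c_\theta:=\sqrt\theta(1-\sqrt\theta)$.

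\subsection{Small $m$ region}
For $s_0\le s<t_2/F$, take
\begin{equation}\label{e:small}
\cW=0,\qquad\Phi=\frac{\nu s^{-1-\nu}}{1-s^{-\nu}}+F(\log q)'(Fs),
\end{equation}
with $w=1$ and $\varphi'=(1-s^{-\nu})q(Fs)$. The first term of $\Phi$ will dominate the attraction of the nuclei. The second spends almost all of the positivity supplied by the field. Indeed, by \eqref{e:q},
\[
2(\varphi')^2\Phi\ge\nu s^{-1-\nu}q(Fs)^2-\theta F,\qquad\varphi'\Phi^2\le C(s^{-2}+F^2).
\]
By \eqref{e:m1}, $\sigma-\theta g^2\ge(1-\sqrt\theta)\sigma\ge c_\theta$. Hence
\[
A\ge c_\theta F+\tfrac\nu4m^{-1-\nu}q(Fm)^2-C(m^{-1-\mu}+F^2).
\]
If $Fm\le\gamma^2/2$, then $q(Fm)^2\ge\gamma^2/2$. Otherwise $m^{-1-\nu}\le2F/\gamma^2$. In both cases the first two terms add up to at least $c(F+m^{-1-\nu})$. Since $\nu<\mu$, we obtain \eqref{e:key} in this region for $s_0$ large and $F_0$ small.

\subsection{Large $m$ region}
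For $s\ge t_2/F$, take $\varphi'=0$ and
\begin{equation}\label{e:large}
\cW=-\frac\theta{2s}\,\omega(Fs/t_3),\qquad t_3:=\max\{t_2,\ M,\ 4C_0/c_\theta\}.
\end{equation}
By \eqref{e:m1}, $2g\cW\sum z_j\ge-\sqrt\theta\,\sigma$. Also $\cW\ne0$ only where $1/s\le F/t_3$. Therefore
\[
A\ge c_\theta F-2C_0F/t_3-C_1m^{-1-\mu}\ge\tfrac12c_\theta F-C_1m^{-1-\mu}.
\]
As $1/m\le F/t_2$ here, \eqref{e:key} follows for small $F_0$.

\subsection{Determination of $w$ and $\varphi$}
We have
\[
\varphi(s)=\int_{s_0}^s(1-t^{-\nu})q(Ft)dt,\qquad w(s)=\exp\int_{s_0}^s\cW(t)dt.
\]
This pair is admissible, with $s_1=t_2/F$ and with bounds on $w^{(k)}$ independent of $F$ and $s_0$. The bounds \eqref{e:upper} are immediate, as is $w=1$ for $s\le M/F$.

For the last claim, \eqref{e:q} gives $(\beta^2-t/\theta)_+^{1/2}\le(\beta/\gamma)q(t)$. So, with $Q:=\int_0^mq(Ft)dt$,
\[
\rho_F(|z_+|)\le\rho_F(m/\theta)\le\frac\beta{\theta\gamma}Q,\qquad\varphi(m)\ge(1-s_0^{-\nu})Q-C.
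\]
We may assume $s_0$ was chosen with $1-s_0^{-\nu}>\beta/(\theta\gamma)$. Since $Q\ge cm$ when $m\le M/F$, this proves \eqref{e:lower}, and with it Proposition \ref{p:key}.\qed

\section{The zero field case}\label{s:zero}
Here we study $\alpha$. We show that it is finite, and we prove the bounds on it needed for Theorems \ref{t:sharp} and \ref{t:res}.

\subsection{Finiteness of $\alpha$}
\begin{lemma}\label{l:zero}
Fix $\theta\in(1/2,1)$ and $\tau_0>0$. There are $s_0$ and $C$ such that, for every eigenfunction $\psi$ of $H(0)$ and every $\tau$ with $\tau_0\le\tau<\alpha(\psi)$,
\begin{equation}\label{e:zero}
\int_{m\ge2s_0}m^{-1-\nu}e^{2\varphi(m)}|\psi|^2\le C\|\psi\|_{H^1}^2,\qquad\varphi(s):=\tau\int_{2s_0}^s(1-t^{-\nu})dt.
\end{equation}
The same constants serve if the repulsion is multiplied by a number in $[0,1]$.
\end{lemma}
\begin{proof}
Use Lemma \ref{l:energy} with $F=0$, $w=1$ and $s_1=\infty$. The energy does not enter \eqref{e:A}, and the repulsion was used only through its sign. For $s_0$ large, depending on $\tau_0$,
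\[
A\ge\tfrac\nu4\tau^2m^{-1-\nu}-C\tau m^{-2}-C_1m^{-1-\mu}\ge c\tau^2m^{-1-\nu}.
\]
Let $\chi:=\omega(m/s_0)(1-\omega(m/R))$. Approximating $\psi$ in $H^2$, we may apply \eqref{e:energy} to $f=e^\varphi\chi\psi$, for which $P_\varphi f=e^\varphi[P,\chi]\psi$. On $\{m\le2s_0\}$ we have $\varphi\le0$, so this region contributes at most $C(1+\tau)\|\psi\|^2_{H^1}$ to the left side of \eqref{e:energy}. The contribution of $\{m\ge R\}$ tends to zero as $R\to\infty$, because $e^{\tau|z_+|}\psi\in H^1$.
\end{proof}

If $\alpha(\psi)=\infty$, letting $\tau\to\infty$ shows that $\psi=0$ on $\{m>2s_0\}$. The potential $V$ is locally bounded off a closed null set with connected complement. So unique continuation \cite[Theorem XIII.63]{rs} gives $\psi=0$. The sets $\{\psi\in\cE\mid\alpha(\psi)\ge a\}$ are nested subspaces of a finite dimensional space, so $\alpha(\cdot)$ takes only finitely many values on $\cE$. Hence $\alpha<\infty$.

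\subsection{One electron}\label{s:one}
Let $N=1$, so that $\kappa^2=-E_0$. We show that $\alpha\le\kappa$. The argument is of Froese--Herbst type \cite{frhe82}; general results on directional decay rates are in \cite{hesk17}.

Suppose $\alpha(\psi)>\kappa$ for some $\psi\ne0$, and write $r=|x|$. By \eqref{e:agmon} and Lemma \ref{l:ims}, $e^{ar}\psi\in L^2$ for $a<\kappa$. So H\"older's inequality provides $\beta\in(0,\kappa/2)$ such that
\[
\gamma_*:=\sup\{\gamma\mid e^{\gamma z+\beta r}\psi\in L^2\}>\kappa+\beta.
\]
Also $\gamma_*\le\alpha(\psi)<\infty$. For small $\delta>0$, large $r_0$, and $0<\lambda\le1$, set
\[
\varphi_0:=(\gamma_*-\delta/2)z+\beta r,\qquad\varphi:=\varphi_0+\frac{\delta z}{1+\lambda r},\qquad f:=e^\varphi\omega(r/r_0)\psi\in H^2.
\]
Then $|\nabla\varphi_0|^2-\kappa^2\ge c$ and $|\nabla^k(\varphi-\varphi_0)|\le C_k\delta r^{1-k}$. With $E=E_0$, the function $P_\varphi f$ is supported in $\{r\le2r_0\}$. Let $\mathcal N:=\int r^{-1}(|\nabla f|^2+|f|^2)$. Call a quantity \emph{negligible} if its modulus is at most $C(\delta+r_0^{-\mu})\mathcal N+C_{r_0}$, where $C$ is independent of $\delta$, $r_0$ and $\lambda$, and $C_{r_0}$ is independent of $\lambda$.

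Let $\nabla_T$ denote the part of the gradient tangent to spheres. The Hessian of $\varphi_0$ is $\beta/r$ times the tangential projection. So \eqref{e:id} with $a=\varphi$, together with \eqref{e:v2} and $\|B_\varphi f\|^2\ge\int r^{-1}|B_\varphi f|^2$, shows that
\begin{equation}\label{e:neg1}
\int r^{-1}\big(|\nabla\varphi_0\cdot\nabla f|^2+|\nabla_Tf|^2+|\nabla_T\varphi_0|^2|f|^2\big)
\end{equation}
is negligible. Expanding $\real\langle P_\varphi f,bf\rangle$ shows that
\begin{equation}\label{e:neg2}
\int b\,\big(|\nabla f|^2-(|\nabla\varphi_0|^2-\kappa^2)|f|^2\big)
\end{equation}
is negligible, both for $b=r^{-1}$ and for $b=r^{-1}(\partial_r\varphi_0)^2$.

Now $(\partial_r\varphi_0)^2|\nabla f|^2\le2|\nabla\varphi_0\cdot\nabla f|^2+C|\nabla_Tf|^2$. So \eqref{e:neg1} and \eqref{e:neg2} make $\int r^{-1}(\partial_r\varphi_0)^2|f|^2$ negligible. Adding the last term of \eqref{e:neg1}, we see that $\int r^{-1}|f|^2$ is negligible. By \eqref{e:neg2}, so is $\mathcal N$.

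Thus, for $\delta$ small and $r_0$ large, $\mathcal N$ stays bounded as $\lambda\to0$. By Fatou's lemma,
\[
(1+r)^{-1/2}e^{(\gamma_*+\delta/2)z+\beta r}\psi\in L^2.
\]
Hence $e^{(\gamma_*+\delta/4)z+\beta r}\psi$ is square integrable on $\{z\ge cr\}$, for every $c>0$. For small $c$ it is also square integrable on the complement, since $\beta<\kappa/2$. This contradicts the definition of $\gamma_*$.

\subsection{Two electrons}\label{s:two}
Let $N=2$, and let $E_0$ be the ground state energy. Since the repulsion is positive, $E_0\ge2\Sigma_1$, and so $\kappa^2=\Sigma_1-E_0$. The space $\cE$ is spanned by a positive function $\psi(x_1,x_2)$ times the spin singlet. Lower bounds for such functions are known \cite{casi81}, and we include the short proof of the one we need, $\alpha\le\kappa$.

Let $a>\kappa$. Let $\phi_R\ge0$ be the Dirichlet ground state of $-\Delta+v$ in the ball of radius $R$. Its eigenvalue $e_R$ tends to $\Sigma_1$ as $R\to\infty$. Let $\chi_R\ge0$ be the Dirichlet ground state of the disc of radius $R$. Define $D\in H^2(\R)$ by
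\[
D(z_1):=\iint\psi(y_1,z_1,x_2)\chi_R(y_1)\phi_R(x_2)\,dy_1dx_2,
\]
so that $D>0$ almost everywhere. The outward normal derivatives of $\phi_R$ and $\chi_R$ are nonpositive. So Green's formula and the equation for $\psi$ give
\[
D''\le\big(e_R-E_0+CR^{-2}+o(1)\big)D,\qquad z_1\to+\infty.
\]
For large $R$ and $z_1$, then, $D''\le a^2D$. Hence $e^{-az_1}(D'+aD)$ is eventually nonincreasing. It tends to zero, so it is eventually nonnegative. Therefore $e^{az_1}D$ is eventually nondecreasing and is not in $L^2$. This shows that $\alpha\le a$.

\subsection{Atoms}
Let $v=-Z/|x|$. For $0\ne\psi\in\cE$, put $\alpha_0(\psi):=\sup\{a\mid e^{a|x|}\psi\in L^2\}$. We use the theorem of Froese and Herbst \cite{frhe82}: the number $E_0+\alpha_0(\psi)^2$ is a threshold, and all thresholds are nonpositive. The thresholds are $0$ and the eigenvalues of the operators with fewer electrons, taken without symmetry restrictions.

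\begin{lemma}\label{l:atom}
We have $\alpha_0(\psi)\le\alpha(\psi)\le\sqrt6\,\alpha_0(\psi)$, and hence $\alpha^2\le6|E_0|$. If $N\ge2$ and $E_0+\alpha_0(\psi)^2<\Sigma_2$, then $\alpha(\psi)=\alpha_0(\psi)$.
\end{lemma}
\begin{proof}
The first inequality is clear. For a unit vector $e\in\R^3$, let $\ell_e:=(\sum_j(x_j\cdot e)_+^2)^{1/2}$, so that $|\ell_e-\ell_{e'}|\le|e-e'||x|$. Let $0<a<\alpha(\psi)$. By H\"older's inequality, $e^{a|z_+|+c|x|}\psi\in L^2$ for some $c>0$. So all small spatial rotations of $\psi$ lie in the subspace $\{\phi\in\cE\mid e^{a|z_+|}\phi\in L^2\}$. The connected group $SO(3)$ acts analytically on $\cE$, so all rotations of $\psi$ lie there. That is,
\begin{equation}\label{e:rot}
\exp(a\ell_e)\psi\in L^2\qquad\text{for all }e\text{ and all }a<\alpha(\psi).
\end{equation}
The sum of $\ell_e^2$ over the six signed coordinate directions is $|x|^2$. This gives $\alpha(\psi)\le\sqrt6\,\alpha_0(\psi)$.

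For the last claim, suppose that $\alpha_0(\psi)<a<\alpha(\psi)$ and $E_0+a^2<\Sigma_2$. Using \eqref{e:rot} on a fine net of directions, we get $e^{a|x_j|}\psi\in L^2$ for each $j$. Apply \eqref{e:agmon} with $\Psi=a\min(|x|,k)$, and Lemma \ref{l:ims} with small $\eta$. We obtain
\[
c\|e^\Psi\psi\|^2\le C\|\one_{n(x)\le1}e^{a|x|}\psi\|^2.
\]
The right side is finite, since $|x|\le\max_j|x_j|+C$ where $n(x)\le1$. Letting $k\to\infty$ contradicts $a>\alpha_0(\psi)$.
\end{proof}

\subsection{Three electrons}\label{s:three}
Consider case (c) of Theorem \ref{t:sharp}. After a dilation, $v=-1/|x|$ and the repulsion carries the factor $1/Z$. The one-electron levels are $-1/(4k^2)$, $k\ge1$. As $Z\to\infty$, the operator converges in the norm resolvent sense to the one without repulsion. Thus
\[
E_0\to-\tfrac9{16},\qquad\Sigma_1\to-\tfrac12,\qquad\Sigma_2=-\tfrac14,\qquad\Sigma_3=0,
\]
and $\kappa^2=\Sigma_1-E_0$ for large $Z$. By the min-max principle, every threshold other than $\Sigma_1$ is at least $-5/16$.

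Suppose that, along a sequence $Z\to\infty$, there are unit ground states $\psi_Z$ with $\alpha(\psi_Z)>\kappa$. By Lemma \ref{l:atom}, the threshold $E_0+\alpha_0(\psi_Z)^2$ is not $\Sigma_1$. Hence $\alpha(\psi_Z)\ge\alpha_0(\psi_Z)\ge\frac12-o(1)$. So \eqref{e:zero} holds for $\psi_Z$, uniformly in $Z$, with $\tau=2/5$ and $\theta=3/4$.

A subsequence of $\psi_Z$ converges to a ground state $\psi_\infty$ of the operator without repulsion, and \eqref{e:zero} gives $\alpha(\psi_\infty)\ge3/10$. But $\psi_\infty$ is the Slater determinant of the two lowest spin orbitals and a spin orbital $\phi$ of energy $-1/16$. Pairing $\psi_\infty$ with the first two, we find $\alpha(\phi)\ge3/10>1/4$. This contradicts Section \ref{s:one}. Hence $\alpha\le\kappa$ for large $Z$.

\section{Carleman estimates}
We return to $F>0$. The next estimate resembles an Agmon estimate, but it holds for every $\beta$, whatever the position of $E$ relative to the thresholds.

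\begin{proposition}\label{p:carleman}
Fix $\beta>0$, $S>\frac43\beta^3$ and $M>0$, and let $\rho_F$ be given by \eqref{e:rho}. There are $C,F_0>0$ such that
\begin{equation}\label{e:carleman}
\int_{|z_+|\le M/F}e^{2\rho_F(|z_+|)}|u|^2\le C\|u\|_P^2+e^{S/F}\|Pu\|\,\|u\|_P
\end{equation}
for all $F\in(0,F_0]$, all $E$ with $|E-E_0|\le1$, and all $u$ in the domain of $H(F)$.
\end{proposition}
\begin{proof}
By essential self-adjointness, we may take $u\in C_c^\infty$. Let $\varphi$, $w$ and the constants be those of Proposition \ref{p:key}. Put
\[
R:=\exp\frac{2S_1}{\theta F},\qquad\chi:=\omega(m/s_0)\big(1-\omega(m/R)\big),\qquad f:=e^\varphi\chi u.
\]
For small $F$ we have $R\ge M/F$. By \eqref{e:energy}, \eqref{e:key} and \eqref{e:lower}, the left side of \eqref{e:carleman} is at most
\[
C\|u\|^2+C|\langle P_\varphi f,Gf\rangle|,
\]
where the first term accounts for $\{m\le2s_0\}$. Write $u_1:=|\nabla_zu|+|u|$. Then
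\[
|Gf|\le Ce^\varphi w\,u_1\one_{s_0\le m\le2R},\qquad
|P_\varphi f|\le Ce^\varphi\big(|Pu|+u_1\one_{m\le2s_0}+R^{-1}u_1\one_{R\le m\le2R}\big).
\]
We bound the three resulting terms using \eqref{e:local} and \eqref{e:upper}.

Summing \eqref{e:local} over dyadic values of $1+Fm$ gives $\|wu_1\one_{s_0\le m\le2R}\|\le CR^{(1-\theta)/2}\|u\|_P$. So the first term is at most
\[
Ce^{S_1/F}R^{(1-\theta)/2}\|Pu\|\|u\|_P=Ce^{S_1/(\theta F)}\|Pu\|\|u\|_P.
\]
The second is at most $C\|u\|_P^2$, since $\varphi\le C$ for $m\le2s_0$. The third is at most
\[
Ce^{S_1/F}R^{-1}(FR)^{1-\theta/2}\|u\|_P^2\le Ce^{S_1/F}R^{-\theta/2}\|u\|_P^2=C\|u\|_P^2.
\]
As $S_1/\theta<S$, we obtain \eqref{e:carleman} for small $F$.
\end{proof}

\section{Lifetime and resonance estimates}\label{s:res}
Since the elements of $\cE$ decay exponentially, they lie in the domain of $H(F)$, and
\begin{equation}\label{e:quasi}
\|(H(F)-E_0)\Pi\|\le CF.
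\end{equation}
We write $\one_I$ for the spectral projection of $H(F)$ onto a set $I\subset\R$.

\begin{proof}[Proof of \eqref{e:decay}]
We know from Section \ref{s:zero} that $\alpha<\infty$. We claim that, for $\psi\in\cE$ and $S>\frac43\alpha^3$,
\begin{equation}\label{e:spread}
\sup\big\{\|\one_I\psi\|\ \big|\ I\text{ an interval, }|I|\le2e^{-S/F}\big\}\longrightarrow0,\qquad F\to0^+.
\end{equation}
If not, then along a sequence $F\to0$ there are such intervals, with centers $E_F$, for which $u_F:=\one_I\psi$ satisfies $\langle u_F,\psi\rangle=\|u_F\|^2\ge c$. By \eqref{e:quasi}, $E_F\to E_0$. Pass to a weak limit $u$ of $u_F$. Then $u\ne0$, and $(H(0)-E_0)u=0$ in the sense of distributions. So $u\in\cE$.

Choose $\beta>\alpha$ with $\frac43\beta^3<S$. Since $\|(H(F)-E_F)u_F\|\le e^{-S/F}\|\psi\|$, the right side of \eqref{e:carleman} stays bounded for $u_F$. Also $\rho_F(s)\to\beta s$ locally uniformly. Weak lower semicontinuity on compact sets now gives $e^{\beta|z_+|}u\in L^2$. This contradicts $\beta>\alpha$ and proves \eqref{e:spread}.

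Let $\phi$ be a unit vector, and let $I_k:=[k/T,(k+1)/T)$, $k\in\mathbb Z$. Majorize the indicator function of $[0,T]$ by $e^{1-t^2/T^2}$. The spectral theorem and Schur's test give
\[
\frac1T\int_0^T|\langle e^{-itH(F)}\psi,\phi\rangle|^2dt\le C\sum_k\|\one_{I_k}\psi\|^2\|\one_{I_k}\phi\|^2\le C\sup_k\|\one_{I_k}\psi\|^2.
\]
Summing over an orthonormal basis of $\cE$ and using \eqref{e:spread}, we obtain \eqref{e:decay}.
\end{proof}

\begin{proof}[Proof of \eqref{e:survive}]
We may assume $S>0$. Choose $\beta<\kappa$ and $\eta>0$ with $S_0:=\frac43\beta^3>S+2\eta$. Put $L:=\beta^2/F$, and consider the semibounded operator
\[
\widetilde H:=H(0)-F\sum_j\min(z_j,L)\ \ge\ H(0)-N\beta^2.
\]
We first study its eigenfunctions. For $R$ as in Lemma \ref{l:ims}, let
\[
\Psi:=\sum_j\big(\rho_F(\max(z_j,2R))-\rho_F(2R)\big).
\]
Then $|\nabla\Psi|^2+F\sum\min(z_j,L)\le\beta^2n(x)+2NRF$. By \eqref{e:kappa}, $\Sigma_n-E_0-\beta^2n\ge\kappa^2-\beta^2$ for $n\ge1$. So, for $R$ large and $F$ small,
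\begin{equation}\label{e:gap}
\widetilde H-E_0\ \ge\ \widetilde H-E_0-|\nabla\Psi|^2\ \ge\ c-C\one_K,
\end{equation}
where $K:=\{n(x)=0\}$ is compact. In particular, the spectrum of $\widetilde H$ near $E_0$ is discrete.

Let $\phi$ be a unit eigenfunction of $\widetilde H$ with eigenvalue $\lambda$, where $|\lambda-E_0|\le\sqrt F$. From \eqref{e:agmon} and \eqref{e:gap} we get $\|e^\Psi\phi\|\le C$. Using \eqref{e:agmon} again,
\begin{equation}\label{e:phidecay}
\|e^\Psi\phi\|_{H^1}\le C.
\end{equation}
Any weak limit $\phi_0$ of such eigenfunctions as $F\to0$ lies in $\cE$. Along the corresponding sequence, $(\widetilde H-E_0)(\phi-\phi_0)\to0$, and $\one_K(\phi-\phi_0)\to0$ by Rellich's theorem. So \eqref{e:gap} shows that $\phi\to\phi_0$ in norm. Consequently $\|(1-\Pi)\phi\|\to0$, uniformly over all such $\phi$. For small $F$, an orthonormal family of them therefore has at most $\dim\cE$ members. Since $\|(\widetilde H-E_0)\psi\|\le CF$, the vector $\psi$ is within $O(\sqrt F)$ of their span.

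It is thus enough to prove, for each such $\phi$, that
\begin{equation}\label{e:conc}
\|\phi-\one_{[\lambda-\delta_0,\lambda+\delta_0]}\phi\|\longrightarrow0,\qquad\delta_0:=e^{-(S_0-2\eta)/F}.
\end{equation}
Indeed, \eqref{e:conc} gives $e^{-itH(F)}\phi=e^{-it\lambda}\phi+o(1)$, uniformly for $0\le t\le e^{S/F}$.

Let $\tilde\phi:=\phi\prod_j(1-\omega(z_j-L+1))$ and $f:=(H(F)-\lambda)\tilde\phi$. Then $f$ is supported in the set $X:=\{L\le\max_jz_j\le L+1\}$, and \eqref{e:phidecay} gives
\[
\|f\|^2+\|\phi-\tilde\phi\|^2\le Ce^{-S_0/F}.
\]
On $X$ we have $L\le|z_+|\le\sqrt N(L+1)$, so $2\rho_F(|z_+|)=S_0/F$ there. For $\delta_0\le\delta\le1$, let $I_\delta:=\{t\mid\delta<|t-\lambda|\le2\delta\}$. Apply \eqref{e:carleman} with $E=\lambda$, and with $S_0+\eta$ in place of $S$. For $u$ in the range of $\one_{I_\delta}$, it gives
\[
\|u\|^2_{L^2(X)}\le C\big(e^{-S_0/F}+e^{\eta/F}\delta\big)\|u\|^2\le Ce^{\eta/F}\delta\|u\|^2.
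\]
By duality, $\|\one_{I_\delta}f\|^2\le Ce^{\eta/F}\delta\|f\|^2$. Hence
\[
\|\one_{I_\delta}\tilde\phi\|^2\le\delta^{-2}\|\one_{I_\delta}f\|^2\le C\delta^{-1}e^{-(S_0-\eta)/F}.
\]
The sum of these bounds over $\delta=2^k\delta_0\le1$, $k\ge0$, is at most $Ce^{-\eta/F}$. The spectrum at distance at least $1$ from $\lambda$ contributes at most $\|f\|^2$. This proves \eqref{e:conc} and completes the proof of Theorem \ref{t:life}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Sections \ref{s:one}, \ref{s:two} and \ref{s:three} show that $\alpha\le\kappa=(\Sigma_1-E_0)^{1/2}$ in the three cases. Now apply \eqref{e:half}.
\end{proof}

For Theorem \ref{t:res}, we recall the standard facts on Stark resonances of atoms \cite{hesi81}; see also \cite{si88,hu90}. Fix a small $\vartheta>0$, and let
\[
H_\vartheta(F):=-e^{-2i\vartheta}\Delta+e^{-i\vartheta}V-Fe^{i\vartheta}\sum_jz_j.
\]
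Each $\psi\in\cE$ has complex dilates $\psi_{\pm\vartheta}$. The $\psi_\vartheta$ form the eigenspace of $H_\vartheta(0)$ at $E_0$. For $\psi,\psi'\in\cE$ we have $\langle\psi_\vartheta,\psi'_{-\vartheta}\rangle=\langle\psi,\psi'\rangle$, and
\begin{equation}\label{e:dil}
\langle(H(F)-\zeta)^{-1}\psi,\psi'\rangle=\langle(H_\vartheta(F)-\zeta)^{-1}\psi_\vartheta,\psi'_{-\vartheta}\rangle,\qquad\imag\zeta>0.
\end{equation}
Moreover, $E_0$ is stable in the following sense. If $\mathcal D$ is a small disc centered at $E_0$, then, as $F\to0$, the resolvent of $H_\vartheta(F)$ is uniformly bounded on $\partial\mathcal D$, and the Riesz projection $\Pi_\vartheta(F)$ for $\mathcal D$ converges in norm to $\Pi_\vartheta(0)$. The resonances issuing from $E_0$ are the eigenvalues of the restriction $h_F$ of $H_\vartheta(F)$ to the range of $\Pi_\vartheta(F)$.

\begin{proof}[Proof of Theorem \ref{t:res}]
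The bound $\alpha^2\le6|E_0|$ is part of Lemma \ref{l:atom}. Let $\mathcal M(\zeta):=\Pi(H(F)-\zeta)^{-1}\Pi$, as an operator on $\cE$. By the maximum principle, $(H_\vartheta(F)-\zeta)^{-1}(1-\Pi_\vartheta(F))$ is uniformly bounded in $\mathcal D$. So \eqref{e:dil} gives
\begin{equation}\label{e:pole}
\mathcal M(\zeta)=J_F'(h_F-\zeta)^{-1}J_F+O(1),\qquad\zeta\in\mathcal D,\quad\imag\zeta>0,
\end{equation}
where $J_F\psi:=\Pi_\vartheta(F)\psi_\vartheta$ and $\langle J'_Fu,\psi'\rangle:=\langle u,\psi'_{-\vartheta}\rangle$. By stability, $J_F$, $J_F'$ and their inverses are uniformly bounded.

Let $S>S'>\frac43\alpha^3$ and $\delta:=e^{-S/F}$. Suppose that $|\imag\zeta(F)|\le\delta$ along a sequence $F\to0$, and take $\zeta:=\real\zeta(F)+i\delta$. Then \eqref{e:pole} gives $\delta\|\mathcal M(\zeta)\|\ge c$. On the other hand, let $I$ be the interval of radius $e^{-S'/F}$ about $\real\zeta$. By the spectral theorem and \eqref{e:spread},
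\[
\delta\|\mathcal M(\zeta)\|\le\|\one_I\Pi\|^2+\delta e^{S'/F}\longrightarrow0.
\]
This contradiction proves \eqref{e:width}.

Finally, let $\cE$ be spanned by one unit vector $\psi$, and take $\phi$, $\lambda$ and $\delta_0$ as in \eqref{e:conc}. Then $|\langle\phi,\psi\rangle|\to1$, so \eqref{e:conc} holds with $\psi$ in place of $\phi$. Hence $\imag\mathcal M(\lambda+i\delta_0)\ge c/\delta_0$. By \eqref{e:pole}, $|\zeta(F)-\lambda-i\delta_0|\le C\delta_0$, and so $\Gamma(F)\le C\delta_0$. Since $S_0-2\eta$ can be taken arbitrarily close to $\frac43\kappa^3$, the upper bound follows. The statement about helium now follows from Theorem \ref{t:sharp}(b).
\end{proof}

\end{document}
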